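\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
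\title[A converse to the Schwarz lemma]{Positive holomorphic sectional curvature: a converse to the Schwarz lemma and fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact complex manifolds are dominated by a compact Hermitian manifold with positive holomorphic sectional curvature. They are exactly those which carry no non-zero Finsler pseudometric of non-positive curvature, and each of them becomes positively curved after multiplication by projective spaces. We use this to solve the fundamental group problem for Hermitian metrics: \emph{every finitely presented group} is the fundamental group of a compact Hermitian manifold with positive holomorphic sectional curvature. For \emph{every finite group} the manifold can be chosen projective.
\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

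Let $f:(X,h)\to(Y,g)$ be a holomorphic map of Hermitian manifolds, with $X$ compact. X.-K. Yang \cite{Yang18c} attached to it the generalized energy density
\[
\mathscr Y([W])=\frac{|df(W)|_g^2}{|W|_h^2}
\]
on the projective bundle $\P(T_X)$. At a maximum point $[W]$ he differentiated $\mathscr Y$ in the single direction $W$, so that only holomorphic sectional curvatures appear. It follows that $f$ is constant if $h$ has positive and $g$ has non-positive holomorphic sectional curvature.

This argument uses very little of the metric $g$. We show that, once $g$ is replaced by the following weaker object, it gives the \emph{only} obstruction to dominating $Y$ by a positively curved manifold. Manifolds are connected, and curvature always refers to the Chern connection.

\begin{definition}
A \emph{non-positively curved pseudometric} on a complex manifold $Y$ is an upper semicontinuous function $F:T_Y\to[0,\infty)$ such that $F(\lambda v)=|\lambda|F(v)$ for $\lambda\in\C$, and $\log F(c')$ is subharmonic or identically $-\infty$ for every holomorphic disc $c$ in $Y$.
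\end{definition}

\noindent Notions of this kind go back to Grauert--Reckziegel \cite{GR65}. Examples are Hermitian metrics with non-positive holomorphic sectional curvature, and the functions $|s|^{1/k}$ with $s\in H^0(Y,\mathrm{Sym}^kT^*_Y)$.

\subsection*{Part I. A converse to the Schwarz lemma}

\begin{theorem}\label{main}
For a compact complex manifold $Y$ of dimension $n\geq1$, the following are equivalent.
\begin{enumerate}
\item For some $d$, the product $Y\times(\P^{48n-1})^d$ has a Hermitian metric with positive holomorphic sectional curvature.
\item There is a dominant meromorphic map to $Y$ from a compact Hermitian manifold with positive holomorphic sectional curvature.
\item Every non-positively curved pseudometric on $Y$ is zero.
\end{enumerate}
\end{theorem}

\noindent For K\"ahler metrics the corresponding question is governed by rational curves. A compact K\"ahler manifold with positive holomorphic sectional curvature is projective and rationally connected, by Heier--Wong \cite{HW20} in the projective case and Yang \cite{Yang18} in general. Morphisms from semi-positively curved K\"ahler manifolds were studied by Matsumura \cite{Mat18}, who also raised structure questions for Hermitian metrics. In the direction of existence, Hitchin's method \cite{Hit75} and its extension in \cite{AHZ18} give positive curvature on projective bundles over a base which is already positively curved. No such metric on the base is assumed in Theorem \ref{main}. The theorem determines all possible bases of the maximal rationally connected (MRC) fibration:

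\begin{corollary}\label{mrc}
A non-uniruled projective manifold is birational to the base of the MRC fibration of some projective manifold carrying a Hermitian metric with positive holomorphic sectional curvature if and only if it has no non-zero non-positively curved pseudometric.
\end{corollary}

\subsection*{Part II. Fundamental groups}

Tsukamoto \cite{Tsu57} proved that compact K\"ahler manifolds with positive holomorphic sectional curvature are simply connected. His proof uses the K\"ahler condition, and leaves the following question.

\begin{problem}\label{prob}
What does a Hermitian metric with positive holomorphic sectional curvature impose on the fundamental group of a compact complex manifold?
\end{problem}

\noindent Simple connectedness was conjectured by Yang--Zheng under the stronger assumption of positive real bisectional curvature \cite[Conjecture~1.6]{YZ19}. Under that assumption it was proved by Zhang--Zhang \cite{ZZ23} for manifolds which admit a K\"ahler metric. Recently Lin--Ren \cite{LR26} disproved the conjecture on a Hopf surface, so the group $\Z$ occurs. The complete answer to Problem \ref{prob} is that nothing is imposed.

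\begin{theorem}\label{groups}
Every finitely presented group is the fundamental group of a compact Hermitian manifold with positive holomorphic sectional curvature.
\end{theorem}

\noindent On manifolds which admit a K\"ahler metric there are restrictions, and \cite[Conjecture~1.9]{Yang20} would allow only the trivial group. Among linear groups we can say exactly which ones occur.

\begin{theorem}\label{finite}
Every finite group is the fundamental group of a projective manifold which has a Hermitian metric with positive holomorphic sectional curvature. Conversely, if a compact K\"ahler manifold has such a Hermitian metric, then every finite-dimensional linear representation of its fundamental group has finite image.
\end{theorem}

\noindent The second assertion follows quickly from a theorem of Brunebarbe--Klingler--Totaro \cite{BKT13}; the new part is the first.

\medskip
The main work is the implication $(3)\Rightarrow(1)$ of Theorem \ref{main}. It has three steps.
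\begin{enumerate}
\item[(A)] We regard $\P(T_Y)$ as the set of rays of rank one in the cone of semi-positive forms on $T_Y^*$, and run a Perron process in this cone. An obstruction of rank one is a non-positively curved pseudometric. Obstructions of higher rank are excluded at an extremum of the energy density. We obtain finitely many metrics on $Y$, each positively curved wherever it is minimal among them.
\item[(B)] We join these metrics in a family $G(y,\tau)$, $\tau\in[0,1]^d$, which at each point is positively curved or strictly monotone in one of the parameters.
\item[(C)] We let $\tau_a$ be the length coordinate of a long thin metric on a projective space, and convert monotonicity into positive curvature.
\end{enumerate}

\begin{remark}
The local barrier in (A) is of the same type as \cite[Example~2.2]{YZ19}. The oscillations in (B) and (C) are modelled on those of Nash \cite{Nas54}. The metrics in (C) have a neck of Hopf type; that Hopf surfaces can be positively curved is due to Lin--Ren \cite{LR26}. The free actions used for Theorem \ref{finite} adapt a construction of Oguiso--Schr\"oer \cite{OS11}.
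\end{remark}

In Section \ref{s2} we prove $(2)\Rightarrow(3)$. Steps (A) and (B) occupy Sections \ref{s3} and \ref{s4}, and step (C) occupies Sections \ref{s5} and \ref{s6}. Theorems \ref{groups} and \ref{finite} are proved in Section \ref{s7}.

\section{The generalized energy density and pseudometrics}\label{s2}

\subsection{Curvature along holomorphic curves}
For a Hermitian form $g$ we write $g(v)=g(v,\bar v)$, and $g>g'$ means that $g-g'$ is positive definite. We regard $\p\bp\psi$ as a Hermitian form. For a metric $g$ put
\begin{equation}\label{curv}
\cR_g(v)=R(v,\bar v,v,\bar v)=-(\p_v\p_{\bar v}g)(v)+|(\p_vg)(v,\cdot)|_g^2 .
\end{equation}
Let $\square$ denote $\p^2/\p\zeta\p\bar\zeta$ at $\zeta=0$. If $c(\zeta)$ is a holomorphic germ with $c'(0)=v$, completing the square gives
\begin{equation}\label{test}
-\square\, g(c')=\cR_g(v)-g\big(c''(0)+\Gamma(v,v)\big),
\end{equation}
where $\Gamma$ denotes the Christoffel symbols. Thus $\cR_g(v)$ is the maximum of $-\square g(c')$ over all such germs (compare \cite{Wu73}). A germ attaining the maximum is called \emph{extremal}. We also use
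\begin{equation}\label{conf}
\cR_{e^{-\psi}g}(v)=e^{-\psi}\big(\cR_g(v)+\p\bp\psi(v)\,g(v)\big).
\end{equation}

\subsection{Non-positively curved pseudometrics}

\begin{lemma}\label{basic}
Let $F$ be a non-positively curved pseudometric on a compact complex manifold $Y$.
\begin{enumerate}
\item If $g$ is a Hermitian metric and $F^2\leq g$ almost everywhere on $T_Y$, then $F^2\leq g$ everywhere.
\item If $F$ vanishes on a non-empty open subset of $T_Y$, then $F=0$.
\item Let $f:X\dashrightarrow Y$ be a meromorphic map from a complex manifold, with indeterminacy set $I$. Then $F\circ df$ extends from $X\setminus I$ to a non-positively curved pseudometric $f^*F$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a chart let $c(\zeta)=y+\zeta v+\zeta^2a+\zeta^3b$. For $\zeta\neq0$ the map $(a,b)\mapsto(c(\zeta),c'(\zeta))$ is an affine isomorphism. By Fubini's theorem there is $(a,b)$ such that $F(c')^2\leq g(c')$ for almost all small $\zeta$. The sub-mean value inequality gives the same bound at $\zeta=0$.

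(2) Let $Z$ be the interior of $\{F=0\}$ and let $(y,v)\in\overline Z$, $v\neq0$. Fix a small $\eps>0$. Any vector near $(y,v)$ and any vector near $(y+\eps v,v)$ are the velocities at $0$ and $\eps$ of a cubic disc in the chart. If one of them lies in $Z$, then $\log F(c')\equiv-\infty$. Hence $(y+\eps v,v)\in Z$, and then $(y,v)\in Z$. The complement of the zero section is connected, so $F=0$.

(3) If a disc $c$ is not contained in $I$, then $f\circ c$ extends holomorphically. Given $x_0\in I$, choose a small $w$ with $x_0+\zeta w\notin I$ for $|\zeta|=1$. For $x\notin I$ near $x_0$ and small $v$, the discs $x+\zeta v+\zeta^2w$ have their boundaries in a fixed compact subset of $X\setminus I$. By the maximum principle $F\circ df$ is locally bounded, and we extend it by taking upper limits. Given a disc $c$ in a chart, choose $(x_j,v_j)\to(c(0),c'(0))$, $x_j\notin I$, realizing the upper limit. Add affine functions to $c$ to get discs with these initial data. Their sub-mean value inequalities pass to the limit by Fatou's lemma.
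\end{proof}

\noindent\emph{The proof of $(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem \ref{main}.} The first implication is clear. Let $f:(X,h)\dashrightarrow Y$ be as in (2), and let $F$ be a non-positively curved pseudometric on $Y$. The energy density
\[
\mathscr Y([W])=\frac{(f^*F)(W)^2}{h(W)}
\]
is upper semicontinuous on $\P(T_X)$, so it has a maximum at some $[W]$. Suppose the maximum is positive, and let $c$ be an extremal germ for $h$ with velocity $W$. By \eqref{test}, $\square\log h(c')\leq-\cR_h(W)/h(W)<0$. Hence $\log\mathscr Y([c'])$ is strictly subharmonic near $0$ and has a maximum there, which is impossible. So $f^*F=0$. Since $f$ is a submersion somewhere, $F=0$ by Lemma \ref{basic}(2). \qed

\section{The energy density on the cone of Hermitian forms}\label{s3}

Fix a Hermitian metric $g_0$ on the compact manifold $Y$, with norm $|\cdot|$.

\begin{proposition}\label{system}
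Suppose that every non-positively curved pseudometric on $Y$ is zero. Then there are Hermitian metrics $g_1,\dots,g_r$ on $Y$ such that, for every $i$ and every $y\in Y$, either $g_i$ has positive holomorphic sectional curvature at $y$, or $g_i(y)>g_j(y)$ for some $j$.
\end{proposition}

Let $\mathcal S\to Y$ be the bundle of semi-positive Hermitian forms on $T_Y^*$. It contains the inverses of metrics and the forms $v\otimes\bar v$, $v\in T_Y$. The trace with respect to $g_0$ is a proper function on $\mathcal S$. It extends the energy density, since $\tr(v\otimes\bar v)=|v|^2$.

A \emph{patch} is a pair $(U,H)$, where $U$ is a relatively compact domain in a chart and $H^{-1}$ is a metric with positive holomorphic sectional curvature near $\overline U$. Its \emph{shadow} is $\{(y,H')\in\mathcal S:y\in U,\ H'<H(y)\}$. Put $\cU_0=\{\tr<1\}$. Let $\cU_{k+1}$ be the union of $\cU_k$ and the shadows of all patches whose values on $\p U$ lie in $\cU_k$. The set $\cU=\bigcup_k\cU_k$ is open, and with each form it contains all smaller ones. By compactness of $\p U$,
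\begin{equation}\label{fill}
\text{a patch with boundary values in $\cU$ has its shadow in $\cU$.}
\end{equation}

We build patches by the following observation. Let $E$ be the bundle spanned by $\p_1,\dots,\p_k$ near a compact subset of $\C^n$, and let $H_1^{-1}$ be a metric on $E$ with $R^E(v,\bar v,v,\bar v)>0$ for $0\neq v\in E$. Then, for small $\delta>0$, the inverse of
\begin{equation}\label{thicken}
H=H_1+\delta e^{|z|^2}\sum_{j>k}\p_j\otimes\bar\p_j
\end{equation}
has positive holomorphic sectional curvature on that set. Indeed, its curvature at $v=(v',v'')$ is $R^E(v,\bar v,v',\bar v')+\delta^{-1}e^{-|z|^2}\|v\|^2\|v''\|^2$, where $\|\cdot\|$ is the Euclidean norm.

\begin{lemma}\label{rankone}
The function $F(v)=\inf\{\lambda>0:\lambda^{-2}v\otimes\bar v\in\cU\}$ is a non-positively curved pseudometric.
\end{lemma}

\begin{proof}
It is homogeneous, bounded by $|v|$, and upper semicontinuous because $\cU$ is open. It suffices to treat small embedded discs, so let $c(\zeta)=(\zeta,0)$, $|\zeta|\leq1$, in coordinates $(z_1,z'')$. Let $q$ be a polynomial with $F(c')<|e^q|$ on $|\zeta|=1$. We must show $F(c'(0))\leq|e^{q(0)}|$.

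Put $W=e^{-q(z_1)}\p_1$. For small $r$ we have $W\otimes\bar W\in\cU$ on $\{|z_1|=1,\|z''\|\leq r\}$. Given $\eta>0$, let
\[
H_1=e^{\eta(|z_1|^2-1)-C\|z''\|^2}\,W\otimes\bar W .
\]
For large $C$, all values of $H_1$ on the boundary of $\{|z_1|<1,\|z''\|<r\}$ lie in $\cU$. The curvature of $H_1^{-1}$ in the direction $\p_1$ is positive. So \eqref{thicken} is a patch with boundary values in $\cU$ for small $\delta$. By \eqref{fill}, $F(W(0))\leq e^{\eta/2}$. Now let $\eta\to0$.
\end{proof}

\begin{lemma}\label{higher}
If $\cU$ contains all forms of rank one, then $\cU=\mathcal S$.
\end{lemma}

\begin{proof}
Otherwise the trace attains its minimum on $\mathcal S\setminus\cU$ at a form $H_0$ of rank $k\geq2$. Choose coordinates centred at its base point with $H_0=\sum_{j\leq k}\p_j\otimes\bar\p_j$, and extend $H_0$ by this formula. Let $\gamma$ be the restriction of $g_0(0)$ to $E$, and let $T=\tr H_0(0)$. With $z'=\sum_{j\leq k}z_j\p_j$, set
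\[
K=H_0+\Lambda\Big(z'\otimes\bar z'-\frac{\gamma(z')}{T}H_0\Big),\qquad H_1=\frac{Te^{-\|z\|^2}}{\tr K}\,K .
\]
Since $\tr K=\tr H_0+O(\|z\|^3)$, the $2$-jet of the scalar factor does not depend on $\Lambda$. Hence the curvature of $H_1^{-1}$ at the origin, in a direction $v\in E$, is
\[
\Lambda\|v\|^2\big(\|v\|^2-\gamma(v)/T\big)+O(\|v\|^4),
\]
with an error independent of $\Lambda$. The number $T$ is the sum of the $k\geq2$ positive eigenvalues of $\gamma$. So this curvature is positive for large $\Lambda$, at the origin and hence on a small closed ball.

On the boundary of the ball $\tr H_1<T$. Multiply $H_1$ by a constant slightly larger than $1$ and apply \eqref{thicken}. We get a patch with $H(0)>H_0$ whose boundary values have trace less than $T$, and so lie in $\cU$. By \eqref{fill}, $H_0\in\cU$, a contradiction.
\end{proof}

\noindent\emph{The proof of Proposition \ref{system}.} By the two lemmas $\cU=\mathcal S$. Every form lies below one of trace greater than $1$, and hence in the shadow of a patch used in the construction of $\cU$. Cover the compact set $\overline{\cU_0}$ by finitely many such shadows. The boundary values of a patch used for $\cU_{k+1}$ are covered by $\cU_0$ and finitely many shadows used for $\cU_k$. Descending on $k$, we obtain finitely many patches $(U_i,h_i^{-1})$ covering $Y$, such that each $y\in\p U_i$ lies in some $U_j$ with $h_j(y)<h_i(y)$.

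By compactness there is an open cover $U_i'\Subset U_i$ such that each $y\in\overline{U_i}\setminus U'_i$ lies in some $U'_j$ with $h_j(y)<h_i(y)$. Choose $C$ with $Cg_0>h_j$ on $\overline{U_j}$ for all $j$, and cut-off functions $\chi_i$ supported in $U_i$ and equal to $1$ on $U_i'$. The metrics $g_i=\chi_ih_i+(1-\chi_i)Cg_0$ have the required property. \qed

\section{Regular families of Hermitian metrics}\label{s4}

\begin{definition}
Let $Q\subset\R^d$ be a product of compact intervals. A \emph{family} is a Hermitian metric $G(\cdot,\tau)$ on $Y$ depending smoothly on $\tau\in Q$, such that $\p_aG=\p G/\p\tau_a$ is negative definite on the face where $\tau_a$ is least and positive definite on the opposite face. A point $(y,\tau)$ is \emph{regular} if $G(\cdot,\tau)$ has positive holomorphic sectional curvature at $y$, or if some $\p_aG(y,\tau)$ is positive or negative definite.
\end{definition}

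\begin{proposition}\label{family}
If $Y$ has metrics $g_1,\dots,g_r$ as in Proposition \ref{system}, then it has a family all of whose points are regular.
\end{proposition}

Put $M=4n$. By Whitney's embedding theorem and scaling, there are real functions $\lambda_1,\dots,\lambda_M$ on $Y$ with
\begin{equation}\label{phases}
\sum_m|\p\lambda_m(v)|^4\geq|v|^4 .
\end{equation}
For a field $B$ of Hermitian forms let $q_B(v)=-\Re(\nabla^2_{v,\bar v}B)(v)$, where $\nabla$ is the Chern connection of $g_0$.

\begin{lemma}\label{corr}
For every $K>0$ there are a field $B$ with arbitrarily small $C^1$ norm and a real function $f$ on $Y$ such that $q_B(v)\geq K|v|^4$ whenever $\p f(v)=0$.
\end{lemma}

\begin{proof}
We construct, by induction on $m$, pairs $(B,f)$ with
\begin{equation}\label{ind}
q_B(v)>(K+1)\sum_{i\leq m}|\p\lambda_i(v)|^4-1\quad\text{if } |v|=1,\ \p f(v)=0 .
\end{equation}
For $m=0$ take $B=0$ and $f=0$. Suppose \eqref{ind} holds and put $\lambda=\lambda_{m+1}$. For small $a>0$ it still holds on the compact set of unit vectors with $|\p f(v)|\leq a|\p\lambda(v)|$. Set $\tilde f=f+a\nu^{-1}\sin\nu\lambda$ and
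\[
\tilde B=B-\frac{K+1}{\nu^2}\Big(\frac2a\cos(\nu\lambda)\Re(\p f\,\overline{\p\lambda})+\frac14\cos(2\nu\lambda)|\p\lambda|^2\Big).
\]
If $\p\tilde f(v)=0$, then $\p f(v)=-a\cos(\nu\lambda)\p\lambda(v)$, and therefore
\[
q_{\tilde B}(v)=q_B(v)+(K+1)\big(2\cos^2\nu\lambda-\cos2\nu\lambda\big)|\p\lambda(v)|^4+O(\nu^{-1}).
\]
The bracket equals $1$, and $\|\tilde B-B\|_{C^1}=O(\nu^{-1})$. For large $\nu$ this completes the step. The case $m=M$ and \eqref{phases} give the lemma.
\end{proof}

\begin{lemma}\label{channel}
Let $G_0$ be a family over $Q$, let $\tau^0$ be an interior point of $Q$, and put $g=G_0(\cdot,\tau^0)$. Let $\cV$ be an open set in the bundle of positive definite forms on $T_Y$. Suppose that at each non-regular point either $G_0>g$ or $G_0\in\cV$. Then there is a family over some $Q\times[-S,S]$ which restricts to $G_0$ on an interior slice $Q\times\{s_0\}$, and whose values at non-regular points all lie in $\cV$.
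\end{lemma}

\begin{proof}
Call a point \emph{tame} if it is regular or if the value there lies in $\cV$. This is an open condition on the $2$-jet. The set $C_0$ of non-tame points of $G_0$ is compact and misses $Y\times\p Q$. For small $\eta>0$ the family
\[
G_1=(1+\eta+\eta|\tau-\tau^0|^2)\,g
\]
satisfies $G_1<G_0$ on $C_0$. It is tame outside $C_1=Y\times\{\tau^0\}$, and $G_1>G_0$ on $C_1$.

\emph{Step 1: a barrier between $G_0$ and $G_1$.} For $i=0,1$ choose a cut-off function $\rho_i$ equal to $1$ near $C_i$ and supported in $\{G_i>G_{1-i}\}\setminus(Y\times\p Q)$, such that $1-\rho_i$ vanishes to infinite order at each of its zeros. Put
\begin{gather*}
h=(1-\rho_0)(1-\rho_1),\qquad P=G_0+G_1,\\
G_*=(1-\rho_1)G_0+(1-\rho_0)G_1,\qquad D_i=G_*-G_i,\qquad G^*=G_*+hP .
\end{gather*}
The supports of $\rho_0$ and $\rho_1$ are disjoint. The form $D_i$ is positive definite where $\rho_i<1$, and vanishes to infinite order where $\rho_i=1$.

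At a boundary point of $\{h>0\}$ some $\rho_i$ equals $1$, the point is not in $C_i$, and $G^*$ has the same jet as $G_i$. Near $Y\times\p Q$ we have $G^*=2P$. Hence the non-tame points of $G^*$ in $\{h>0\}$ form a compact subset of $\{h>0\}\setminus(Y\times\p Q)$. Let $\chi$ be a cut-off function supported in the latter set and equal to $1$ near these points.

Choose $K>1$ with $\cR_{G^*}(v)+(K-2)|v|^4\geq0$, and take $(B,f)$ from Lemma \ref{corr}, with $B$ so small that $hP+\chi B\geq hP/2$. Let $\alpha(s)$ be smooth, equal to $1$ for $s\leq-1$ and to $0$ for $s\geq0$, with $\alpha'<0$ in between. Let $\beta$ be smooth, even and supported in $[-1,1]$, with $\beta(0)=1$, $\beta''(0)<0$ and $s\beta'(s)\leq0$. Writing $\sigma=s-\Lambda f(y)$, define
\[
\tilde G(y,\tau,s)=G_*-\alpha(\sigma)D_0-\alpha(-\sigma)D_1+\beta(\sigma)(hP+\chi B).
\]
This form is positive definite. Near $\p Q$ it is a non-zero combination of $G_0$ and $G_1$ with non-negative coefficients independent of $\tau$, so the sign conditions on the faces of $Q$ hold.

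\emph{Step 2: the non-tame points of $\tilde G$.} If $\sigma\leq-1$, or if $\sigma\leq0$ and $\rho_0=1$, then $\tilde G$ has the same jet as $G_0$. If $-1<\sigma<0$ and $\rho_0<1$, then $\p_s\tilde G>0$. The symmetric statements hold for $\sigma\geq0$. There remain the points with $\sigma=0$ and $h>0$. At such a point \eqref{curv} gives
\[
\cR_{\tilde G}(v)=\cR_{G^*}(v)+\chi q_B(v)+|\beta''(0)|\Lambda^2|\p f(v)|^2(hP+\chi B)(v)+O(\|B\|_{C^1})|v|^4,
\]
with an error independent of $f$ and $\Lambda$. Since $h$ has a positive lower bound on $\supp\chi$, for large $\Lambda$ the two middle terms add up to at least $\chi(K-1)|v|^4$. The value and the $\tau$-derivatives of $\tilde G$ differ from those of $G^*$ by $O(\|B\|_{C^0})$. All these errors vanish outside $\supp\chi$.

Suppose $B$ was chosen small enough. Then the points with $\chi=1$ have positive curvature. The closure of $\{0<\chi<1\}$ is a compact set of tame points of $G^*$, and they remain tame. So do the points outside $\supp\chi$, where the curvature has not decreased. Thus all non-tame points of $\tilde G$ lie in
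\begin{equation}\label{left}
\{(y,\tau)\in C_0,\ \sigma\leq0\}\ \cup\ \{(y,\tau)\in C_1,\ \sigma\geq0\}.
\end{equation}

\emph{Step 3: a tilt.} Let $S=\Lambda\max|f|+3$, $s_0=1-S$, $\mu=(S-1)(\rho_0-\rho_1)$, and
\[
G=\exp\big(\delta(s-\mu)^2-\delta(s_0-\mu)^2\big)\,\tilde G,\qquad|s|\leq S .
\]
Where $\rho_0=1$ we have $\p_s\tilde G\leq0$. So for every $\delta>0$, $\p_sG<0$ on $\{\rho_0=1,\ s<S-1\}$, and likewise $\p_sG>0$ on $\{\rho_1=1,\ s>1-S\}$. These two sets contain a neighbourhood of \eqref{left}. By compactness all other points remain tame for small $\delta$, and the sign conditions on the faces of $Q$ persist. Near $s=\pm S$ the form $\tilde G$ is independent of $s$, so $\pm\p_sG>0$ at $s=\pm S$. Finally $G=G_0$ at $s=s_0$.
\end{proof}

\noindent\emph{The proof of Proposition \ref{family}.} Choose $C>1$ with $Cg_i>g_1$ for all $i$. Take a smooth path which goes from $Cg_1$ down to $g_1$ and back through multiples of $g_1$, then along a segment to $Cg_2$, down to $g_2$ and back, and so on up to $Cg_r$, with non-zero speed at its two ends. This is a family with $d=1$ which contains each $g_j$ as an interior slice. Let $\cV_j$ be the set of forms greater than $g_i$ for some $i>j$. The values at non-regular points lie in $\cV_0$. Apply Lemma \ref{channel} successively with $g=g_j$ and $\cV=\cV_j$, for $j=1,\dots,r$. As $\cV_r$ is empty, the last family is regular everywhere. \qed

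\section{Curvature estimates on a long projective space}\label{s5}

Let $N=24n$, so that $N$ is even and $2N>9M+4$. On $\P=\P(\C^N\oplus\C^N)$, with homogeneous coordinates $[z:z']$, put
\[
t=\log\frac{|z|^2}{|z'|^2},\qquad\theta=\p t,\qquad\omega=\p\bp\log|z|^2,\qquad\omega'=\p\bp\log|z'|^2 .
\]
Thus $\p\bp t=\omega-\omega'$. \emph{Periodic} will mean invariant under $z\mapsto e^{2\pi N}z$, which translates $t$ by $4\pi N$. A germ $c$ in $\{z'\neq0\}$ is \emph{straight} if its projection $[z']$ is extremal for the Fubini--Study metric, that is, if $-\square\omega'(c')=2\omega'(c'(0))^2$.

\subsection{The neck}
On $\{z\neq0,z'\neq0\}$ we measure vectors with $k_\circ=|\theta|^2+\omega+\omega'$. Let $\Omega$ be the standard complex symplectic form on $\C^N$, and put
\[
m(t,z')=\sum_{j=1}^Ne^{\sqrt{-1}\,jt/2N}\,\frac{(\bar z'_j)^2}{|z'|^2},\qquad S=m\,\frac{\Omega(z,dz)}{|z|^2},\qquad E=2\Re(\bar\theta S).
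\]
The $(1,0)$-form $S$ is well defined and periodic. The function $D=|m_t-m|^2-2|m_{tt}-m_t|^2$ depends only on $t$ and $[z']$, and its mean value in $t$ is
\[
\langle D\rangle=\sum_j\Big(1+\frac{j^2}{4N^2}\Big)\Big(1-\frac{j^2}{2N^2}\Big)\frac{|z_j'|^4}{|z'|^4}\geq\frac1{2N}.
\]
Let $b(t,[z'])$ be a smooth periodic solution of $b_{tt}=D-\langle D\rangle$. Let $E'$ and $b'$ be obtained by exchanging $z$ and $z'$. For $\sigma\in[0,1]$ set $\eta=(1-\sigma)\eta_0$, $\eta'=\sigma\eta_0$ and
\[
k^\sigma=k_\circ+\eta E+\eta'E'+(\eta^2b+\eta'^2b')|\theta|^2 .
\]

\begin{lemma}\label{neck}
For each small $\eta_0>0$ there is $\kappa\in(0,1]$ such that, for every $\sigma$, every unit vector $w$ is the velocity of a germ $c$ with
\[
-\square k^\sigma(c')\geq\kappa+\tfrac14\omega(w).
\]
If $\sigma=0$ the germ can be taken straight, and if moreover $\omega'(w)=0$ it can be taken with $[z']$ constant.
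\end{lemma}

\begin{proof}
Take unit vectors $z_0,z_0'$ and consider the germs
\[
z=e^{t_0/2+p\zeta}\big(z_0+u\zeta+\tfrac12a\zeta^2\big),\qquad z'=z'_0+u'\zeta+\tfrac12a'\zeta^2,
\]
with $u,a\perp z_0$ and $u',a'\perp z_0'$. Their velocity is $w=(p,u,u')$, with $\theta(w)=p$, $\omega(w)=|u|^2$ and $\omega'(w)=|u'|^2$. Put $r^2=|u|^2+|u'|^2=1-|p|^2$. Omitting $\zeta^2$, $\bar\zeta^2$ and terms of higher order,
\begin{align*}
\theta(c')&=p+(|u|^2-|u'|^2)\bar\zeta+(\langle a,u\rangle-\langle a',u'\rangle)|\zeta|^2,\\
\omega(c')&=|u|^2+2\Re(\langle a,u\rangle\zeta)+(|a|^2-2|u|^4)|\zeta|^2,
\end{align*}
and similarly for $\omega'$. Hence
\begin{equation}\label{k0}
-\square k_\circ(c')=r^4+\big(|p|^2|u|^2-|a+pu|^2\big)+\big(|p|^2|u'|^2-|a'-pu'|^2\big).
\end{equation}
To the same order $S(c')=\nu\cdot(\Omega(z_0,u)+\Omega(z_0,a)\zeta)$, where $\nu=m\,e^{p\zeta-\bar p\bar\zeta}/(1+|u\zeta|^2)$. At the origin
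\[
\nu_{\bar\zeta}=\bar p(m_t-m)+O(r),\qquad\square\nu=|p|^2(m_{tt}-m)+O(r).
\]
The linear form $\Omega(z_0,\cdot)$ has norm one and kills $z_0$. Let $e$ be the vector orthogonal to its kernel with $\Omega(z_0,e)=-p^2\overline{(m_t-m)}$, and choose $a=-pu+\eta e$. For bounded $a'$ we find
\begin{align*}
-\square E(c')&=2\eta|e|^2-2\Re\big(\bar p|p|^2(m_{tt}-m_t)\Omega(z_0,u)\big)+O\big(r(|u|+\eta)\big),\\
-\square\big(b|\theta(c')|^2\big)&=-b_{tt}|p|^4+O(r).
\end{align*}
Now $|e|=|p|^2|m_t-m|$, and
\[
2\eta|p|^3|m_{tt}-m_t||u|\leq\tfrac12|p|^2|u|^2+2\eta^2|p|^4|m_{tt}-m_t|^2 .
\]
So the first bracket of \eqref{k0}, together with the contributions of $\eta E$ and $\eta^2b|\theta|^2$, is at least
\begin{equation}\label{bracket}
\tfrac12|p|^2|u|^2+\eta^2\langle D\rangle|p|^4-C\eta r(|u|+\eta).
\end{equation}
The symmetric choice of $a'$ gives the same bound for the primed terms. If $\sigma=0$ we take $a'=0$ instead; then the germ is straight and the primed terms vanish.

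Finally $\frac12r^4=\frac12r^2|u|^2+\frac12r^2|u'|^2$ and $r^2+|p|^2=1$, while Young's inequality gives
\[
C\eta r(|u|+\eta)\leq\tfrac14|u|^2+\tfrac18r^4+C'\eta^{8/3}.
\]
Since $\eta^2+\eta'^2\geq\eta_0^2/2$, we obtain
\[
-\square k^\sigma(c')\geq\tfrac14|u|^2+\tfrac14r^4+\frac{\eta_0^2}{4N}|p|^4-2C'\eta_0^{8/3}.
\]
For small $\eta_0$ the last three terms add up to at least a positive multiple of $\eta_0^2$.
\end{proof}

\subsection{The cap}
Let $\P^-=\{z'\neq0\}$. It is a vector bundle over $\P^{N-1}$, with vertical tangent bundle $\ker\omega'$. Fix a smooth function $\phi(t)>0$ such that $\phi=t$ for $t\geq2$, $\phi''>0$ for $t<2$, and $\phi-e^t$ is constant for $t\ll0$. Then $0<\phi'\leq1$, and
\begin{equation}\label{levi}
\p\bp\phi(t)=\varpi-\phi'\omega',\qquad\varpi=\phi''|\theta|^2+\phi'\omega .
\end{equation}
The form $\varpi$ is smooth and semi-positive on $\P^-$. It is positive definite on $\ker\omega'$ where $t<2$, including along $z=0$. Choose $t_1\in(0,2)$ with $\phi'(t_1)\geq7/8$, and a cut-off function $\gamma(t)$ equal to $0$ for $t\leq0$ and to $1$ for $t\geq t_1$. Put
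\[
\hat k=e^{t-\phi}\Big(|\theta|^2+\omega+\gamma\big(\eta_0E+\eta_0^2b|\theta|^2\big)\Big)+\omega' .
\]
Since $e^t(|\theta|^2+\omega)=\p\bp e^t+e^t\omega'$, this is a smooth metric on $\P^-$. It equals $k^0$ for $t\geq2$. We measure vectors on $\P^-$ with the metric obtained for $\eta_0=0$, which is $k_\circ$ for $t\geq2$.

\begin{lemma}\label{cap}
For small $\eta_0$, and after decreasing $\kappa$, the restriction of $\hat k$ to each fibre of $\P^-$ satisfies $\cR(w)\geq\kappa|w|^4$.
\end{lemma}

\begin{proof}
For $\eta_0=0$ the restriction is $e^{-\phi}|dz|^2$. By \eqref{conf} it is positively curved on the compact set $t\leq t_1$, and this persists for small $\eta_0$. For $t\geq t_1$ the restriction is $e^{t-\phi}k^0$, and $\p\bp(\phi-t)\geq-\omega/8$ on the fibre. We may assume $k^0\leq2k_\circ$. Then \eqref{conf} and Lemma \ref{neck} give the bound.
\end{proof}

We now fix $\eta_0$ and $\kappa$, with $\hat k(w)\leq2|w|^2$.

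\subsection{An oscillating perturbation}
Let $\vartheta_1,\dots,\vartheta_M$ be $(1,0)$-forms and $f$ a real function on $\P^-$, all depending smoothly on a parameter $x\in\mathbb T=(\R/2\pi\Z)^M$. For $\xi\in\C^M$, $w\in T_{\P^-}$, $\chi\in[0,1]$ and $x_0\in\mathbb T$, put $x=x_0+2\Re(\zeta\xi)$ and
\begin{equation}\label{Psi}
\Psi=\max_c\Big\{-\square\Big[\hat k(c')+2\chi\Re\sum_m\bar\xi_m\vartheta_m(x)(c')+\chi^2f(x,c)|\xi|^2\Big]\Big\},
\end{equation}
where $c$ runs over the straight germs with velocity $w$. Their accelerations form an affine space over $\ker\omega'$, on which the expression is a strictly concave quadratic function. So $\Psi$ is continuous, and homogeneous of degree four in $(\xi,w)$.

\begin{lemma}\label{twist}
For every $K>0$ one can choose $\vartheta_m$ and $f$, periodic for $t\geq2$, with the following property. For each $\delta>0$ there is $\Lambda_0$ such that
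\[
\Psi+\Lambda_0\big(|\xi|^2\varpi(w)+\omega'(w)^2\big)\geq\tfrac\kappa2|w|^4+(\chi^2K-\delta)|\xi|^4 .
\]
\end{lemma}

\begin{proof}
Identify the tangent space of $\P^{N-1}$ at $[z]$ with $z^\perp$. The covectors which kill the line orthogonal to $\ker\Omega(z,\cdot)$ form a smooth bundle of rank $N-2$. Pull back finitely many spanning sections by $[z:z']\mapsto[z]$, and cut them off in $t<-1$. Add finitely many forms supported in $t<0$ which span the cotangent bundle over $t\leq-1$. We obtain a finite-dimensional space $\mathcal L$ of forms on $\P^-$, whose restrictions to $\ker\omega'$ span a space of dimension at least $N-2$ at each point.

Let the $\vartheta_m$ be trigonometric polynomials in $x$ of degree at most $3$ with coefficients in $\mathcal L$. For $q\in\P^-$ put
\[
L(q,x,\xi)=\sum_{l,m}\bar\xi_l\bar\xi_m\frac{\p\vartheta_m}{\p x_l}(x)\Big|_{\ker\omega'_q}.
\]
Call $x$ \emph{bad for $q$} if $L(q,x,\xi)=0$ for some $\xi\neq0$. Trigonometric polynomials of degree at most $3$ have arbitrary $1$-jets at three distinct points. So the vanishing of $L(q,x^i,\xi^i)$ for three distinct $x^i$ imposes at least $6(N-2)$ independent real linear conditions on the coefficients. The data $(q,x^i,[\xi^i])$ vary in a manifold of real dimension
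\[
4N-2+3(3M-2)<6(N-2).
\]
By Sard's theorem we can choose the coefficients so that each $q$ has at most two bad points.

For each $q$ there is then a function on $\mathbb T$ with negative definite Hessian at the bad points of $q$. The bad set is closed, so the same function works for nearby $q$. A partition of unity in $q$ gives $f(x,q)$ with negative definite $x$-Hessian on the whole bad set. For $t\geq0$ the bad set depends only on $[z]$, so we can take $f$ to depend only on $(x,[z])$ for $t\geq1$. Multiplying first $f$ and then the $\vartheta_m$ by large constants, we get by compactness
\begin{equation}\label{gain}
\tfrac12|L|^2-|\xi|^2\sum_{l,m}f_{x_lx_m}\xi_l\bar\xi_m\geq K|\xi|^4\quad\text{everywhere.}
\end{equation}

We claim that $\Psi\geq\kappa|w|^4+\chi^2K|\xi|^4$ whenever $|\xi|^2\varpi(w)=\omega'(w)=0$. There are three cases.

If $\xi=0$, the claim is Lemma \ref{cap}.

If $w=0$, a germ with acceleration $a_1\in\ker\omega'$ gives the value
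\begin{equation}\label{value}
-\hat k(a_1)-2\chi\Re L(a_1)-\chi^2|\xi|^2\sum f_{x_lx_m}\xi_l\bar\xi_m .
\end{equation}
Maximize over $a_1$ and use \eqref{gain}.

In the remaining case $t\geq2$ and $w=(p,0,0)$. Take the germ of Lemma \ref{neck}, and replace its acceleration $a=\eta_0e$ by $\eta_0e+a_1$, where $a_1\perp z_0$ and $\Omega(z_0,a_1)=0$. By \eqref{k0} and the formula for $S(c')$, this lowers $-\square k^0(c')$ by exactly $|a_1|^2=\hat k(a_1)$. Here $\vartheta_m$ and $f$ are pulled back by $[z]$, the curve $[z(\zeta)]$ has zero velocity, and $\vartheta_m(e)=0$. So the value is at least $\kappa|w|^4$ plus \eqref{value}. The norm of $L$ is attained on such vectors $a_1$, and the claim follows again from \eqref{gain}.

Up to periodicity, the parameters with $|\xi|^2+|w|^2=1$ form a compact set. On it the continuous function $\Psi-\frac\kappa2|w|^4-(\chi^2K-\delta)|\xi|^4$ is positive at all zeros of the non-negative function $|\xi|^2\varpi(w)+\omega'(w)^2$. This gives $\Lambda_0$.
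\end{proof}

\section{The construction of positively curved metrics}\label{s6}

\begin{proposition}\label{real}
If $Y$ has a family $G$ over $Q=[0,1]^d$ all of whose points are regular, then $X=Y\times(\P^{2N-1})^d$ has a Hermitian metric with positive holomorphic sectional curvature.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} The open sets $U_a^\pm=\{\pm\p_aG>0\}$ cover the compact subset of $Y\times Q$ where the curvature is not positive. Choose cut-off functions $\chi_a^\pm$ supported in $U_a^\pm$ such that the interiors of the sets $\{\chi_a^\pm=1\}$ still cover it. We require $\chi_a^-=1$ near $\tau_a=0$ and $\chi_a^+=1$ near $\tau_a=1$. Choose further cut-off functions $\nu_a^\pm,\mu_a^\pm$ supported in $U_a^\pm$, with $\nu_a^\pm=1$ near $\supp\chi_a^\pm$ and $\mu_a^\pm=1$ near $\supp\nu_a^\pm$.

For $v\in T_Y$ write $\xi=(\p\lambda_m(v))_m$; by \eqref{phases}, $|\xi|\geq|v|$. Put $\chi_a=\chi_a^++\chi_a^-$. There are $c_1,K>0$ with
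\begin{equation}\label{base}
\cR_{G(\cdot,\tau)}(v)+K\sum_a\chi_a^2|\xi|^4\geq c_1|v|^4 .
\end{equation}
There are $C_0,c_0>0$ such that $|\p_aG(v)|\leq C_0|v|^2$ everywhere, and $|\p_aG(v)|\geq c_0|\xi|^2$ on $\supp\chi_a$. Choose $A\geq1$ and $\delta>0$ with
\[
\frac{C_0^2}{2\kappa A}\leq\frac{c_1}{4d},\qquad\delta|\xi|^4\leq\frac{c_1}{4d}|v|^4 .
\]
Take $\vartheta_m,f,\Lambda_0$ from Lemma \ref{twist}, and then $\Lambda\geq1$ with $c_0\Lambda\geq\Lambda_0$ and $A\Lambda^2-2\geq\Lambda_0$. The last parameter is a large integer multiple $\ell$ of $4\pi N$. We put $\eps=1/(\Lambda\ell)$.

\emph{Step 2: the metric.} The involution $\iota[z:z']=[e^{\ell/2}z':z]$ sends $t$ to $\ell-t$ and $k^\sigma$ to $k^{1-\sigma}$. We use it to transport the norm of Section \ref{s5} from $t\leq\ell/2$ to $t\geq\ell/2$. Let $\psi$ be the smooth function on $\P$ equal to $\phi(t)$ for $t\leq\ell/2$ and to $\ell-\phi(\ell-t)$ for $t\geq\ell/2$. On the $a$-th projective factor put
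\[
\tau_a=\psi/\ell=\Lambda\eps\psi .
\]
In this way $G$ and the cut-off functions are defined on $X$. For large $\ell$ we have $\chi_a^-=1$ where $t_a\leq2$, and $\chi_a^+=1$ where $t_a\geq\ell-2$.

We define a form $\mathfrak g_a$ using the $a$-th factor, and drop the index $a$ from the cut-off functions. Outside $\supp\nu^-\cup\supp\nu^+$ let
\[
\mathfrak g_a=\eps^2A\Lambda^2k^\sigma,\qquad\sigma=\tfrac12(1-\mu^-+\mu^+).
\]
Where $\mu^-=1$, put $\rho=\nu^-+(1-\nu^-)A\Lambda^2$ and $x=\eps^{-1/2}(\lambda_1,\dots,\lambda_M)$, and let
\begin{align*}
\mathfrak g_a={}&\eps^2\big(\rho\hat k+(A\Lambda^2-\rho)\omega'\big)\\
&+2\eps^{3/2}\chi^-\Re\sum_m\overline{\p\lambda_m}\,\vartheta_m(x)+\eps(\chi^-)^2f(x,\cdot)\sum_m|\p\lambda_m|^2 .
\end{align*}
Where $\mu^+=1$, use the same formula with $\chi^+,\nu^+$ and the pull-backs of $\hat k,\omega',\vartheta_m,f$ by $\iota$. The definitions agree on overlaps. Set
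\[
h=G+\sum_a\mathfrak g_a .
\]
Write a tangent vector of $X$ as $W=(v,\eps^{-1/2}w_1,\dots,\eps^{-1/2}w_d)$. Then, with constants independent of $\ell$,
\[
h(W)\geq C^{-1}\Big(|v|^2+\eps\sum|w_a|^2\Big)-C\eps|v|\Big(|v|+\sum|w_a|\Big).
\]
So $h$ is a Hermitian metric for large $\ell$.

\emph{Step 3: the test curves.} Normalize $|v|^2+\sum|w_a|^2=1$. We apply \eqref{test} to
\[
\zeta\longmapsto\big(c_Y(\zeta),c^1(\eps^{-1/2}\zeta),\dots,c^d(\eps^{-1/2}\zeta)\big).
\]
Here $c_Y$ is extremal for $G(\cdot,\tau)$ with velocity $v$, and $c^a$ is one of the germs of Section \ref{s5} with velocity $w_a$, specified below. By periodicity, all tensors on $\P$ and the $2$-jets of these germs are bounded in suitable charts, uniformly in $\ell$.

Along the curve $\p_\zeta\tau_a=O(\sqrt\eps)$ and $\square\tau_a=\Lambda\p\bp\psi(w_a)$. So $G$ contributes
\[
\cR_{G(\cdot,\tau)}(v)-\Lambda\sum_a\p_aG(v)\,\p\bp\psi(w_a)+O(\sqrt\eps).
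\]
The value of $\mathfrak g_a$ on the velocity is $\eps$ times a function of $\zeta'=\eps^{-1/2}\zeta$, and the factor $\eps$ cancels in $\square$. As functions of $\zeta'$, the cut-off functions and $\p\lambda_m(c_Y')$ are constant up to $O(\sqrt\eps)$ in $C^2$, and $x=x_0+2\Re(\zeta'\xi)$ up to the same error. Therefore
\begin{equation}\label{sum}
\cR_h(W)\geq\cR_{G(\cdot,\tau)}(v)+\sum_aI_a-O(\sqrt\eps),
\end{equation}
where $I_a$ is the sum of $-\Lambda\p_aG(v)\p\bp\psi(w_a)$ and the contribution of $\mathfrak g_a$ with these coefficients frozen. We claim
\begin{equation}\label{Ia}
I_a\geq\frac\kappa2|w_a|^4+K\chi_a^2|\xi|^4-\frac{c_1}{2d}|v|^4 .
\end{equation}
Write $w=w_a$. By the symmetry $\iota$ there are three cases.

\emph{Case $\nu^-=\nu^+=0$.} Here $|\p\bp\psi(w)|=|\omega(w)-\omega'(w)|\leq|w|^2$. The germ of Lemma \ref{neck} gives
\[
I_a\geq\kappa A\Lambda^2|w|^4-C_0\Lambda|v|^2|w|^2\geq\frac\kappa2|w|^4-\frac{C_0^2}{2\kappa A}|v|^4 .
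\]

\emph{Case $\nu^->0$, $\chi^-=0$.} Here $t\geq2$, $\p_aG<0$ and $1\leq\rho\leq A\Lambda^2$. The straight germ of Lemma \ref{neck} gives
\begin{align*}
I_a&\geq\rho\kappa|w|^4+2(A\Lambda^2-\rho)\omega'(w)^2-C_0\Lambda|v|^2\omega'(w)\\
&\geq\frac\kappa2|w|^4+\frac\kappa2A\Lambda^2\omega'(w)^2-C_0\Lambda|v|^2\omega'(w)\geq\frac\kappa2|w|^4-\frac{C_0^2}{2\kappa A}|v|^4 .
\end{align*}

\emph{Case $\chi^->0$.} Here $\rho=1$. Take the germ attaining the maximum in \eqref{Psi}. By \eqref{levi},
\begin{align*}
I_a&\geq\Psi+c_0\Lambda|\xi|^2\varpi(w)+2(A\Lambda^2-1)\omega'(w)^2-C_0\Lambda|v|^2\omega'(w)\\
&\geq\Psi+\Lambda_0\big(|\xi|^2\varpi(w)+\omega'(w)^2\big)-\frac{C_0^2}{4A}|v|^4,
\end{align*}
and Lemma \ref{twist} applies.

This proves \eqref{Ia}. Combining \eqref{base}, \eqref{sum} and \eqref{Ia}, we get
\[
\cR_h(W)\geq\frac{c_1}2|v|^4+\frac\kappa2\sum_a|w_a|^4-O(\sqrt\eps),
\]
which is positive for large $\ell$.
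\end{proof}

\noindent\emph{The proof of $(3)\Rightarrow(1)$ in Theorem \ref{main}.} Apply Propositions \ref{system} and \ref{family}, rescale $Q$ to $[0,1]^d$, and apply Proposition \ref{real}. \qed

\medskip
\noindent\emph{The proof of Corollary \ref{mrc}.} Necessity is $(2)\Rightarrow(3)$. Sufficiency is $(3)\Rightarrow(1)$, because for non-uniruled $Y$ the projection $Y\times(\P^{48n-1})^d\to Y$ is the MRC fibration. \qed

\section{Fundamental groups}\label{s7}

Multiplication by projective spaces preserves the fundamental group and projectivity. So it suffices to find manifolds with the given groups which satisfy condition (3) of Theorem \ref{main}.

\subsection{Twistor spaces}

\noindent\emph{The proof of Theorem \ref{groups}.} A finitely presented group is the fundamental group of a closed oriented smooth four-manifold. By Taubes \cite{Tau92}, its connected sum with sufficiently many copies of $\overline{\C\P^2}$ has an anti-self-dual metric. The twistor space $Y$ of this metric is a compact complex threefold. It is an $S^2$-bundle whose fibres are rational curves with normal bundle $\mathcal O(1)^{\oplus2}$ \cite{AHS78}. In particular $Y$ has the given fundamental group.

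Let $F$ be a non-positively curved pseudometric on $Y$. For any holomorphic map $c:\P^1\to Y$, the function $\log F(c')$ on $\C$ tends to $-\infty$ at infinity, so $F(c')=0$ by the maximum principle. If $c$ is a twistor fibre, then $H^1(\P^1,c^*T_Y(-2))=0$. Hence the deformations of $c$ are unobstructed, and their velocities at $0$ fill an open subset of $T_Y$. By Lemma \ref{basic}(2), $F=0$. \qed

\subsection{Quotients of complex tori}

\begin{proposition}\label{torus}
Let $\Gamma$ be a finite group of automorphisms of a compact complex torus $T$, generated by involutions which have fixed points. Assume that no non-zero holomorphic vector field on $T$ is $\Gamma$-invariant. If $f:T\dashrightarrow Y$ is a $\Gamma$-invariant dominant meromorphic map to a compact complex manifold, then every non-positively curved pseudometric $F$ on $Y$ is zero.
\end{proposition}

\begin{proof}
Give the Lie algebra $V$ of $T$ a $\Gamma$-invariant Hermitian norm. Each generating involution splits it into eigenspaces $V^+\oplus V^-$. There is $\varrho\in(0,1)$ such that every $v\in V$ satisfies $|v^+|\leq\varrho|v|$ for one of them. Let $\tilde F=f^*F$, and let $\mu^2$ be the maximum of the energy density $\tilde F(z,v)^2/|v|^2$ on $T\times\P(V)$.

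For almost every $v$ the line $\C v$ is dense in $T$. For such $v$ the function $\log\tilde F(z+\zeta v,v)$ is subharmonic and bounded above on $\C$, or identically $-\infty$; so it is constant. Upper semicontinuity gives $\tilde F(z',v)\geq\tilde F(z,v)$ for all $z,z'$. Thus $\tilde F(z,v)=\tilde F(v)$ does not depend on $z$.

Take an involution with $|v^+|\leq\varrho|v|$, and a fixed point $z_0$ of it. By invariance,
\[
\Phi(x,s,e)=f(z_0+x+\sqrt s\,e)
\]
is a meromorphic map on $V^+\times\C\times V^-$. Its indeterminacy set has codimension at least two. After discarding a null set of vectors $v$, we can therefore choose $x$ such that $\Phi$ is holomorphic at $(x,0,v^-)$. For $\lambda\neq0$ the germs
\[
c_\lambda(\zeta)=f\big(z_0+x+\zeta(v^++\lambda v^-)\big)=\Phi(x+\zeta v^+,\lambda^2\zeta^2,v^-)
\]
all have the same velocity $W$ at $\zeta=0$. For small $\zeta\neq0$ the map $f$ is holomorphic at the points involved. So $F(c_1')=\tilde F(v)$ and $F(c_\lambda')\leq\mu|v^++\lambda v^-|$ there. Upper semicontinuity and the sub-mean value inequality give
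\[
\tilde F(v)\leq F(W)\leq\mu|v^++\lambda v^-| .
\]
Letting $\lambda\to0$, we get $\tilde F\leq\varrho\mu|v|$ almost everywhere. If $\mu>0$, this holds everywhere by Lemma \ref{basic}(1), contradicting the definition of $\mu$. So $\mu=0$, and $F=0$ by Lemma \ref{basic}(2).
\end{proof}

\begin{lemma}\label{prime}
For every prime $p$ there is a simply connected projective manifold $Y_p$ with a free action of $\Z/p$, which is dominated by a torus as in Proposition \ref{torus}.
\end{lemma}

\begin{proof}
Let $C$ be an elliptic curve and $a\in C$ a point of order $p$. Let $B\subset C^p$ be the abelian variety of tuples with sum zero, and $\varsigma$ the cyclic shift on $B$. Then $1+\varsigma+\dots+\varsigma^{p-1}=0$, and $\varsigma$ fixes $b=(a,\dots,a)\neq0$. On $A=B\times C$ the automorphism $g(x,y)=(\varsigma x,y+a)$ generates a free action of $\Z/p$. Put
\[
T=\Big\{(w_1,\dots,w_p)\in A^p:\sum w_i=(b,0)\Big\},\qquad\Gamma=\mathfrak S_p .
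\]
A translation identifies $T$ equivariantly with the abelian variety of tuples with sum zero. The transpositions have fixed points, and there is no non-zero invariant vector field.

The diagonal action of $g$ preserves $T$ and commutes with $\Gamma$. A fixed point of $g$ on $T/\Gamma$ would be a $g$-invariant effective $0$-cycle of degree $p$ on $A$, hence a single orbit. The sum of an orbit has $B$-component $0\neq b$. So $g$ acts freely on $T/\Gamma$, and also on an equivariant projective resolution $Y_p$, which exists by functorial resolution \cite{Kol07}.

The variety $T/\Gamma$ is the quotient of a vector space by the group generated by the maps $(w_i,w_j)\mapsto(w_j+l,w_i-l)$, with $l$ in the lattice of $A$. Each of these has a fixed point, so $T/\Gamma$ is simply connected by Armstrong's theorem \cite{Arm68}. Resolving quotient singularities does not change the fundamental group \cite[Theorem~7.8]{Kol93}. Hence $Y_p$ is simply connected.
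\end{proof}

\noindent\emph{The proof of Theorem \ref{finite}.} For the trivial group take $\P^1$. Let $G$ be a non-trivial finite group. For each subgroup $H$ of prime order $p$, let $H$ act freely on $Y_p$, and put
\[
Z_H=\{\varphi:G\to Y_p\ :\ \varphi(hx)=h\varphi(x)\text{ for }h\in H\}\cong Y_p^{[G:H]} .
\]
The group $G$ acts by $(g\varphi)(x)=\varphi(xg)$. Evaluation at $x=1$ shows that $H$ acts freely on $Z_H$. Every non-trivial element of $G$ has a power of prime order, so $G$ acts freely on the simply connected projective manifold $Z=\prod_HZ_H$. Thus $Y=Z/G$ is a projective manifold with fundamental group $G$. Proposition \ref{torus} applies to $Y$, with the product of the tori and the product of the groups $\Gamma$. The first assertion now follows from Theorem \ref{main}.

For the converse, a compact K\"ahler manifold whose fundamental group has a finite-dimensional representation with infinite image, over some field, has a non-zero section $s$ of $\mathrm{Sym}^kT^*$ for some $k\geq1$ \cite{BKT13}. Then $|s|^{1/k}$ violates condition (3) of Theorem \ref{main}. \qed

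\section{Further questions}

\subsection{The projective factors}
They cannot be omitted from Theorem \ref{main}. A Kummer surface satisfies (3) by Proposition \ref{torus}, while positive holomorphic sectional curvature forces Kodaira dimension $-\infty$ \cite{Yang16}. Our proof gives no bound for $d$. We do not know whether Theorem \ref{groups} holds in a fixed dimension, or whether a uniruled projective manifold satisfying (3) is itself positively curved.

\subsection{Manifolds of general type}
The projective examples of Section \ref{s7} are dominated by abelian varieties. By Theorem \ref{main}, the question whether a positively curved compact Hermitian manifold can dominate a manifold of general type is equivalent to the following one, which we leave open.

\begin{problem}
Is there a projective manifold of general type and positive dimension on which every non-positively curved pseudometric is zero?
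\end{problem}

\end{document}
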